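\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Sk}{\mathrm{Sk}_A(\Sigma)}
\newcommand{\ca}{\mathrm{cap}}
\newcommand{\cu}{\mathrm{cup}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The theta group for Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

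\begin{abstract}
We prove that the Kauffman bracket skein algebra at a root of unity plays the role of the theta group for the ${\rm SL}(2,\C)$ Hitchin system. The space of level $k$ theta functions on the moduli space of Higgs bundles has a canonical filtered deformation, which is a vector bundle of rank $2^gk^{3g-3}$ over the space of projective structures on the curve. For all $g,k\geq 2$ we construct an action of the skein algebra at $A=-e^{\pi i/2k}$ on this bundle. We show that the fibre over any projective structure is the irreducible representation whose classical shadow is its holonomy. Every irreducible representation with non-elementary shadow arises in this way. This gives an analogue, for complex gauge group at a root of unity, of the Andersen--Ueno isomorphism between geometric and combinatorial quantization.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a smooth projective complex curve of genus $g\geq 2$ and let $k\geq 2$ be an integer. Write $M$ for the moduli space of semi-stable ${\rm SL}(2,\C)$-bundles on $\Sigma$, $M_H$ for that of semi-stable Higgs bundles, and $L$ for the determinant line bundle on either space. The sections of $L^k$ are the non-abelian theta functions of level $k$. For abelian theta functions one knows much more than the dimension of the space they span.

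\begin{thm}[Mumford \cite{Mu}]\label{thm:Mumford}
Let $L$ be an ample line bundle on a complex abelian variety $P$. Its theta group is the group of automorphisms of $L$ covering translations of $P$. Then $H^0(P,L)$ is the only irreducible representation of the theta group on which $\C^*$ acts with weight one.
\end{thm}

In the non-abelian setting, Wilson loops take the place of translations. Put
$$A=-e^{\pi i/2k},$$
a root of unity of order $4k$. The skein algebra $\Sk$ is spanned by framed links in $\Sigma\times[0,1]$, modulo isotopy and the Kauffman relations: a crossing is $A$ times one smoothing plus $A^{-1}$ times the other, and a trivial loop is $-A^2-A^{-2}$. The product is given by stacking.

By the work of Laszlo \cite{La} and of Andersen and Ueno \cite{AU}, $H^0(M,L^{k-2})$ is the state space of the Witten--Reshetikhin--Turaev TQFT, so $\Sk$ acts on it. The analogy with Theorem \ref{thm:Mumford} is developed in \cite{GU}. This is, however, one very special representation. Bonahon and Wong discovered that skein algebras at roots of unity have continuous families of irreducible representations \cite{BW1,BW2}. For our value of $A$, the centre of $\Sk$ is the ring of functions on
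$$X=\big(\mathrm{Hom}(\pi_1\Sigma,{\rm SL}(2,\C))/\!\!/{\rm SL}(2,\C)\big)\big/H^1(\Sigma,\Z/2),$$
and the central character of an irreducible representation is called its {\em classical shadow}. Over each smooth point of $X$ there is exactly one irreducible representation, and its dimension is $2^gk^{3g-3}$ \cite{FKL1,FKL2,FKL3}. For roots of odd order see also \cite{GJS}.

Andersen, Gukov and Pei \cite{AGP}, and independently Halpern-Leistner \cite{HL}, computed the Hitchin character $\dim_tH^0(M_H,L^k)$, the graded dimension for the $\C^*$-action. The authors of \cite{AGP} ask for a geometric construction of complex Chern--Simons theory from these spaces, and for an analogue of the Andersen--Ueno isomorphism comparing it with the combinatorial theory. We prove such a comparison at roots of unity.

The space $H^0(M_H,L^k)$ must first be deformed. Let $\fM$ be the stack of ${\rm SL}(2,\C)$-bundles and $\fL$ its determinant line bundle, so that $\fL^{-2}$ is the square root of the canonical bundle. Consider the space of algebraic differential operators
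$$\cH_k=\mathrm{Diff}_{\fM}(\fL^{-2},\fL^{k-2}),$$
filtered by order. Let $\Op$ be the affine space of projective structures, or opers, on $\Sigma$. Beilinson and Drinfeld \cite{BD} quantized the Hitchin Hamiltonians to an action of $\cO(\Op)$ on $\fL^{-2}$ by differential operators. So $\cO(\Op)$ acts on $\cH_k$ by precomposition.

\begin{thm}\label{thm:Main1}
We have $\gr\cH_k=H^0(M_H,L^k)$, and $\cH_k$ is a free $\cO(\Op)$-module of rank $2^gk^{3g-3}$. Let $\cV_k$ be the corresponding vector bundle on $\Op$. The induced filtration on each fibre $\cV_k(\sigma)$ satisfies
$$\dim_t\gr\cV_k(\sigma)=(1-t^2)^{3g-3}\dim_tH^0(M_H,L^k).$$
\end{thm}

This is a fairly direct consequence of \cite{BD} and the vanishing theorem of \cite{AGP,HL}. We need it with marked points, and give a separate proof of the vanishing in that generality. The space $\cV_k(\sigma)$ is a deformation of the space of level $k$ theta functions on a Hitchin fibre.

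\begin{thm}\label{thm:Main2}
Parallel transport for the Knizhnik--Zamolodchikov connection defines a canonical action of $\Sk$ on $\cV_k$ by holomorphic bundle endomorphisms.
\end{thm}

Let $\hol:\Op\to X$ be the holonomy map. Our main result is the following {\em theta group theorem for Higgs bundles}.

\begin{thm}\label{thm:Main3}
For all $g,k\geq 2$ and every projective structure $\sigma$ on $\Sigma$, the representation of $\Sk$ on $\cV_k(\sigma)$ is irreducible, and its classical shadow is $\hol(\sigma)$. Thus, viewing $\Sk$ as a sheaf of algebras on $X$, the action is an isomorphism
$$\hol^*\Sk\;\cong\;{\mathcal E}nd(\cV_k)$$
of holomorphic bundles of algebras on $\Op$.
\end{thm}

\begin{thm}\label{thm:Main4}
\begin{enumerate}
\item Every irreducible representation of $\Sk$ with non-elementary classical shadow is isomorphic to $\cV_k(\sigma)$, for some complex structure on the surface and some projective structure $\sigma$ compatible with it.
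\item Up to canonical isomorphism, ${\mathbb P}\cV_k(\sigma)$ depends only on the holonomy of $\sigma$, and not on the complex structure.
\item For a fixed complex structure, $\Sk$ acts faithfully on the space of holomorphic sections of $\cV_k$.
\end{enumerate}
\end{thm}

We also obtain the analogue of the basis of theta functions with characteristics. Let $\gamma_1,\dots,\gamma_{3g-3}$ be a pants decomposition. Let $\Gamma$ be the group of tuples $(\zeta_i)$ of $2k$-th roots of unity such that $(\zeta_a\zeta_b\zeta_c)^k=1$ whenever $\gamma_a,\gamma_b,\gamma_c$ bound a pair of pants.

\begin{thm}\label{thm:Main5}
Suppose that the holonomy of $\sigma$ along each $\gamma_i$ has an eigenvalue $\ell_i$ with $|\ell_i|>1$. Then the joint eigenspaces of the $\gamma_i$ are lines, and $\cV_k(\sigma)$ is their direct sum. The eigenvalues are $a_i+a_i^{-1}$, where $a_i^{2k}=\ell_i^2$ and $(a_i)$ runs through a single $\Gamma$-orbit.
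\end{thm}

Physics predicts a statement like Theorem \ref{thm:Main3}. The brane quantization of Gukov and Witten \cite{GW} attaches a module over the quantized character variety to a Hitchin fibre. For the once-punctured torus and the four-punctured sphere, these branes are matched with representations of double affine Hecke algebras in \cite{GKNPS,HNZZ}. Creutzig, Dimofte, Garner and Geer \cite[Section 5.6]{CDGG} propose that the state spaces of their non-semisimple TQFT are sections over $\fM$ of $\fL^k$, twisted by a sheaf depending on a flat connection.

The Wilson loops of Theorem \ref{thm:Main2} are defined by creating a pair of marked points, moving them and annihilating them. This idea is due to Verlinde \cite{V}, and the quadratic relation for the braiding goes back to \cite{TK}. The key step in Theorem \ref{thm:Main3} is that $k$ marked points can be fused into a Hecke modification of the bundle, which the other marked points see only through a sign. The Hecke eigenvalue property of \cite{BD} then determines the spectrum of every simple Wilson loop. The local model for this is the relation between Hecke functors and the quantum Frobenius \cite{AG,ABG}, but our proof uses no quantum groups.

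We treat only ${\rm SL}(2,\C)$ and closed surfaces. Higher rank, and the comparison with the theory of \cite{AK} away from roots of unity, are not addressed.

Section \ref{Recall} states the results that we use from the literature. Theorem \ref{thm:Main1} is proved in Section \ref{Free} and Theorem \ref{thm:Main2} in Section \ref{Skein}. In Section \ref{Hecke} we compute the spectrum of a Wilson loop, and in Section \ref{Proof} we deduce Theorems \ref{thm:Main3} and \ref{thm:Main4}. Section \ref{Pants} contains the proof of Theorem \ref{thm:Main5}.

\section{Borel--Weil--Bott theory, Hecke eigensheaves and the Azumaya locus}\label{Recall}

For a line bundle $\xi$ on $\Sigma$, let $\fM_\xi$ be the stack of rank two bundles $E$ with an isomorphism $\det E\cong\xi$. Its determinant line bundle is $\fL=\det R\Gamma(\Sigma,E)^{-1}$ and its tangent complex is $T=R\Gamma(\Sigma,\ad E)[1]$.

Let $Z$ be the Hecke stack of triples $(x,E'\subset E)$, where $E\in\fM_\xi$ and $Q=E/E'$ has length one and is supported at $x$. Let $\fM'$ be the stack of pairs $(x,E')$ with $E'\in\fM_{\xi(-x)}$, and let $\fL'$ be its determinant line bundle. We have projections $p:Z\to\fM_\xi$ and $p':Z\to\fM'$. For fixed $x$ both are ${\mathbb P}^1$-bundles, and
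\begin{equation}\label{HeckeLines}
p'^*\fL'=p^*\fL\otimes Q,\qquad \Omega_{p'}\cong Q^2,\qquad Rp_*Q^j=S^jE_x\quad(j\geq0).
\end{equation}

\begin{thm}[Teleman \cite{Te}]\label{BWB}
For distinct points $x_i$,
$$H^q\Big(\fM_\xi,\fL^k\otimes\bigotimes_iS^{j_i}E_{x_i}\Big)=0\quad\text{unless}\quad q=\sum_i\Big\lfloor\frac{j_i+1}{k+2}\Big\rfloor.$$
\end{thm}

This is proved in \cite{Te} for trivial $\xi$, which covers all $\xi$ of even degree. By \eqref{HeckeLines}, odd degree reduces to even degree with an extra factor $S^kE_x$ at a new point. That factor contributes zero to the sum.

Let $\cD$ be the sheaf of differential operators on $\fL^{-2}$, regarded as a left module. Thus $\cH_k=H^0(\fM,\fL^k\otimes\cD)$. We also write $\sigma$ for the flat rank two bundle lifting a projective structure $\sigma$, determined by a choice of spin structure.

\begin{thm}[Beilinson and Drinfeld \cite{BD}]\label{BDthm}
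\begin{enumerate}
\item The Higgs stack $T^*\fM_\xi$ is a local complete intersection and its Hitchin map is flat. The derived symmetric powers $S^nT$ are sheaves, and $\gr\cD=\bigoplus_nS^nT$.
\item The algebra $\cO(\Op)$ acts on $\cD$ by $\cD$-module endomorphisms. This action is filtered, and its associated graded is multiplication by the Hitchin Hamiltonians. In particular $\cD$ is flat over $\cO(\Op)$.
\item Let $\cF_\sigma$ be the fibre of $\cD$ at $\sigma\in\Op$. The untwisted $D$-module $\cA=\fL^2\otimes\cF_\sigma$ is the pullback of a $D$-module on the stack of ${\rm PGL}(2,\C)$-bundles. Let $\cA'$ be the pullback of the latter to $\fM'$. The de Rham cohomology of $p^*\cA$ along $p'$ is concentrated in degree one, where it is isomorphic to $\sigma\otimes\cA'$ as a $D$-module on $\fM'$.
\end{enumerate}
\end{thm}

Finally, let $T_n$ be the Chebyshev polynomial with $T_n(a+a^{-1})=a^n+a^{-n}$.

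\begin{thm}[Frohman, Kania-Bartoszynska and L\^e \cite{FKL1,FKL2,FKL3}]\label{FKLthm}
\begin{enumerate}
\item The algebra $\Sk$ is a domain, and is a finite module over its centre. The centre is isomorphic to $\cO(X)$, with $T_k(\gamma)^2$ corresponding to $\rho\mapsto(\tr\rho(\gamma))^2$ for each simple closed curve $\gamma$.
\item The fibre of $\Sk$ at any smooth point of $X$ is the algebra of square matrices of size $2^gk^{3g-3}$.
\item For a pants decomposition $(\gamma_i)$, the element $\prod_iT_{l_i}(\gamma_i)$ is central if $k$ divides every $l_i$ and $\sum_i(l_i/k)\gamma_i=0$ in $H_1(\Sigma,\Z/2)$. Otherwise its reduced trace is zero.
\end{enumerate}
\end{thm}

The identification in (1) is the Chebyshev--Frobenius map of \cite{BW1}, combined for odd $k$ with the description of the skein algebra at $\sqrt{-1}$ in \cite{Ma}. A non-elementary representation has trivial centralizer in ${\rm PGL}(2,\C)$, so it is a smooth point of $X$.

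\section{Proof of the freeness theorem}\label{Free}

For $\vec\jmath=(j_1,\dots,j_m)$ put $V_{\vec\jmath}=\bigotimes_iS^{j_i}E_{x_i}$, a vector bundle on $\fM_\xi\times\Sigma^m$. We call $j_i$ the weight of $x_i$. Let $U_{\vec\jmath}\subset\Sigma^m$ be the open set where the weights located at any one point of $\Sigma$ add up to at most $k$.

Although $\fM_\xi$ is not quasi-compact, the cohomology groups below can be computed on a finite union of Shatz strata, by the weight argument of \cite{TW}. The same argument shows that the direct images to powers of $\Sigma$ of $\fL^k$ tensored with tautological complexes are perfect and commute with base change.

We need the finite union to be independent of $n$ for $\fL^k\otimes V_{\vec\jmath}\otimes S^nT$. Consider the stratum with associated graded bundles $L_1\oplus L_2$, where $d=\deg L_1-\deg L_2\gg0$. Let $\C^*$ act on $L_1,L_2$ with weights $-1,1$. It acts with weight $kd$ on $\fL^k$, and with weight $2$ on the normal bundle, which has rank $d+g-1$. The only negative weights of $T$ occur in $H^0(L_1L_2^{-1})[1]$. This has rank $d+1-g$ and enters $S^nT$ through its exterior powers, so it is outweighed by the determinant of the normal bundle. Once $kd>\sum j_i$, the local cohomology along the stratum therefore has only positive weights and contributes nothing, whatever $n$ is.

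\begin{prop}\label{Vanish}
For $\vec x\in U_{\vec\jmath}$, $n\geq0$ and $q>0$ we have
$$H^q(\fM_\xi,\fL^k\otimes V_{\vec\jmath}\otimes S^nT)=0.$$
\end{prop}

\begin{proof}
Since $S^nT$ is a direct summand of $T^{\otimes n}$, it suffices to treat the latter. Let ${\mathcal K}$ be the direct image to $\Sigma^n$ of $\fL^k\otimes V_{\vec\jmath}\otimes\ad E_{w_1}\otimes\cdots\otimes\ad E_{w_n}$. Then
$$H^q(\fM_\xi,\fL^k\otimes V_{\vec\jmath}\otimes T^{\otimes n})={\mathbb H}^{q+n}(\Sigma^n,{\mathcal K}).$$
We bound the fibre of ${\mathcal K}$ at $\vec w$ by Theorem \ref{BWB}. Suppose that $a$ of the $w_i$ lie at a given point of $\Sigma$. If this is one of the points $x_i$, the highest weights occurring there are at most $k+2a$, and
$$\Big\lfloor\frac{k+2a+1}{k+2}\Big\rfloor\leq a.$$
If it is another point and $a\geq1$, they are at most $2a$, and
$$\Big\lfloor\frac{2a+1}{k+2}\Big\rfloor\leq a-1$$
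because $k\geq2$. So if the $w_i$ take $r$ distinct values outside $\{x_i\}$, the fibre has no cohomology above degree $n-r$. By Nakayama's lemma, the $i$-th cohomology sheaf of ${\mathcal K}$ has support of dimension at most $n-i$. Hence ${\mathcal K}$ has no hypercohomology above degree $n$.
\end{proof}

\begin{prop}\label{Bundle}
The direct image of $\fL^k\otimes V_{\vec\jmath}\otimes\cD$ is a vector bundle $\Phi_\xi(\vec\jmath\,)$ of finite rank on $U_{\vec\jmath}\times\Op$. Its fibre at $(\vec x,\sigma)$ is $H^0(\fM_\xi,\fL^k\otimes V_{\vec\jmath}\otimes\cF_\sigma)$, and the higher cohomology of this sheaf vanishes.
\end{prop}

\begin{proof}
Let $U\subset U_{\vec\jmath}$ be an affine open set. By Proposition \ref{Vanish} and induction on the order, $\fL^k\otimes V_{\vec\jmath}\otimes\cD$ has no higher cohomology on $\fM_\xi\times U$. Its space of sections $H$ satisfies
$$\gr H=H^0(T^*\fM_\xi\times U,\fL^k\otimes V_{\vec\jmath}).$$
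The Hitchin map is flat and its general fibre consists of stable Higgs bundles. So $\gr H$ embeds in the space of sections over the semi-stable locus. By properness of the Hitchin map on the moduli space, the latter is a finite module over the functions on the product of $U$ and the Hitchin base. Hence $H$ is finite over $\cO(U\times\Op)$.

Since $\cD$ is flat over $\cO(\Op)$, a Koszul resolution gives
$$H\otimes^{L}_{\cO(U\times\Op)}\C_{(\vec x,\sigma)}=R\Gamma(\fM_\xi,\fL^k\otimes V_{\vec\jmath}\otimes\cF_\sigma).$$
The left side lies in degrees $\leq0$ and the right side in degrees $\geq0$. Both are therefore concentrated in degree zero, and $H$ is locally free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main1}]
Take $\xi=\cO$ and no marked points. We have $\gr\cH_k=H^0(T^*\fM,\fL^k)$. This equals $H^0(M_H,L^k)$ because the unstable locus has codimension at least two, as in \cite{AGP}. The last paragraph of the previous proof, applied to Hitchin fibres, shows that $\gr\cH_k$ is projective over the functions on the Hitchin base. Being graded, it is free. A homogeneous basis lifts to a basis of $\cH_k$ over $\cO(\Op)$, which gives the formula for $\dim_t$.

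The rank is the dimension of the space of sections of $L^k$ on a general Hitchin fibre. This fibre is a Prym variety of dimension $3g-3$, and $L$ is the restriction of the principal polarization of the spectral Jacobian \cite{BNR}. It has type $(1,\dots,1,2,\dots,2)$ with $g$ twos, so the rank is $2^gk^{3g-3}$.
\end{proof}

\section{Proof of the skein relations}\label{Skein}

We recall the Knizhnik--Zamolodchikov (KZ) connection, see \cite{B,FBZ}. Choose a coordinate $z$ and a trivialization of $\xi$ near each of the distinct points $x_i$. From now on we allow coefficients that are holomorphic in the $x_i$.

The sheaf ${\mathcal G}=\fL^k\otimes\cF_\sigma$ is a module over the differential operators on $\fL^{k-2}$. Pull it back to the space of triples consisting of $\vec x$, $E$, and formal frames of $E$ of determinant one at the $x_i$. One copy of $\widehat{\mathfrak{sl}}_2$ for each point then acts on it at level $k-2$. We write $a_n^{(i)}$ for $a\otimes(z-x_i)^n$. There are also derivations $\partial_i$, which move $x_i$ and keep $E$ and the frames fixed, and $[\partial_i,a_n^{(i)}]=-na_{n-1}^{(i)}$.

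A section $\phi$ of $\Phi_\xi(\vec\jmath\,)$ is the same as a homomorphism to the sections of this pullback from the tensor product of the Weyl modules induced from the spaces $(S^{j_i}\C^2)^*$. Put
$$\nabla_i\phi=\partial_i\circ\phi-\phi\circ L^{(i)}_{-1},$$
where $L_{-1}$ is the Sugawara operator. On the inducing subspace it is given by
\begin{equation}\label{Sugawara}
L_{-1}=\frac1k\sum_aa_{-1}a_0=\frac1k\Big(\frac12h_{-1}h_0+e_{-1}f_0+f_{-1}e_0\Big),
\end{equation}
where $a$ runs through an orthonormal basis for the trace form. As $[L_{-1},a_n]=-na_{n-1}$, the map $\nabla_i\phi$ is again a homomorphism, and the $\nabla_i$ commute. This flat connection depends holomorphically on $\sigma$. Under a change of coordinates, horizontal sections transform so that
$$\phi\prod_i dx_i^{\Delta_{j_i}},\qquad \Delta_j=\frac{j(j+2)}{4k},$$
is invariant. We write $\bL_\xi(\vec\jmath\,)$ for the local system of horizontal sections.

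\begin{lemma}\label{Fusion}
Let $x_1,x_2$ lie in one coordinate disc and have weights $j$ and $1$, with $1\leq j<k$. Put $u=x_1-x_2$ and fix a branch of $\log u$. There is an exact sequence
$$0\to\bL_\xi(j+1,\dots)\to\bL_\xi(j,1,\dots)\to\bL_\xi(j-1,\dots)\to0.$$
The second map is $\phi\mapsto\lim_{u\to0}u^{(j+2)/2k}\phi$. Its kernel consists of the horizontal sections $u^{j/2k}\psi$ with $\psi$ holomorphic, which are identified with $\psi|_{u=0}$. Both maps commute with parallel transport of the pair and of the other points. The maps attached to two disjoint pairs commute.
\end{lemma}

\begin{proof}
By Proposition \ref{Bundle}, $\Phi_\xi(j,1,\dots)$ is a vector bundle across $u=0$. Its restriction to $u=0$ is $\Phi_\xi(j+1,\dots)\oplus\Phi_\xi(j-1,\dots)$.

Use frames along the divisor $x_1+x_2$. Then $a/(z-x_1)$ acts by an operator $R_1(a)$ which is regular at $u=0$. For $u\neq0$ it is $a_{-1}^{(1)}-u^{-1}a_0^{(2)}$ plus positive modes at $x_2$. Hence for $v$ in the inducing subspace
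$$(\nabla_1\phi)(v)=\partial_1\phi(v)-\frac1k\sum_aR_1(a)\phi(a_0^{(1)}v)-\frac{\phi(\Omega v)}{ku},\qquad\Omega=\sum_aa_0^{(1)}a_0^{(2)},$$
and likewise for $\nabla_2$. So the connection is logarithmic along $u=0$. Its exponents are the eigenvalues of $\Omega/k$, which are $j/2k$ and $-(j+2)/2k$ on the two summands. The operators $\nabla_1+\nabla_2$ and $\nabla_i$, $i\geq3$, are regular, and they restrict on $u=0$ to the KZ connections of the summands.

The lemma now follows from the Frobenius expansion at a regular singularity. If the exponents differ by an integer, logarithms can occur, but only in terms of higher order. For two disjoint pairs the connection is logarithmic along a normal crossing divisor, and both iterated limits give the same coefficient of the double expansion.
\end{proof}

Let $S\subset\Sigma$ be an open set over which $\xi$ is trivialized. A {\em framed configuration} $P$ is a finite set of points $x_i\in S$ with non-zero tangent vectors $v_i$. Give each point weight $1$, and evaluate $dx_i^{\Delta}$ on $v_i$, where $\Delta=\Delta_1=3/4k$. We treat the points as odd, so that reordering them introduces the sign of the permutation. This gives a local system $P\mapsto\bL(P)$ on the space of unordered framed configurations, independent of coordinates. Rotating a framing vector acts by a scalar, and a full positive turn acts by $e^{2\pi i\Delta}=-A^3$.

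\begin{prop}\label{Functor}
The parallel transport of $\bL$ along framed braids extends to a functor on framed tangles in $S\times[0,1]$ which satisfies the Kauffman relations and depends holomorphically on $\sigma$.
\end{prop}

\begin{proof}
A framed tangle in general position for the height is a composition of framed braids, maxima and minima. Just below a maximum, or just above a minimum, we see two nearby points whose framings satisfy $-v_1v_2/u^2>0$. For such a pair define $\ca$ by
$$\phi\,(v_1v_2)^{\Delta}=\Big(-\frac{v_1v_2}{u^2}\Big)^{\Delta}\big(\varepsilon\otimes\ca(\phi)+o(1)\big),\qquad u\to0.$$
Here we take the positive branch, and $\varepsilon\in\Lambda^2E_x$ is the trivialization of $\xi$. By Lemma \ref{Fusion}, $\ca$ is well defined and surjective. It does not depend on the coordinate. It does not depend on the order of the two points, because $\varepsilon$ is antisymmetric and the points are odd. It commutes with parallel transport through configurations containing such a pair.

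Let $\beta$ be the positive half twist of the pair, performed with parallel framings. Since changes of framing act by scalars, conjugation defines $\beta$ as an endomorphism of $\bL(P)$ for any framings. By Lemma \ref{Fusion} and the sign rule, $\beta$ acts on $\ker(\ca)$ by $-e^{\pi i/2k}=A$, and on the quotient by $e^{-3\pi i/2k}=-A^{-3}$. There is therefore a unique map $\cu$ with
\begin{equation}\label{Kauffman}
\beta=A+A^{-1}\,\cu\circ\ca.
\end{equation}
Composing with $\ca$ gives $\ca\circ\cu=-A^2-A^{-2}$. It follows that $\beta^{-1}=A^{-1}+A\,\cu\circ\ca$. By uniqueness, $\cu$ also commutes with parallel transport.

We assign $\ca$ to a maximum and $\cu$ to a minimum. The result is invariant under isotopies through tangles in general position. By Cerf theory, two more moves must be checked.

The first exchanges the heights of two critical points. Caps of disjoint pairs commute by Lemma \ref{Fusion}, and a half twist commutes with the cap and the half twist of a disjoint pair. By \eqref{Kauffman} and the surjectivity of caps, cups then commute with caps and cups of disjoint pairs.

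The second cancels a maximum against a minimum. Take three points on a segment, with parallel framings normal to it. We must show that $c=\ca_{12}\cu_{23}$ and $c'=\ca_{23}\cu_{12}$ are the identity. Moving one point past a pair on either side gives
$$\ca_{12}\,\beta_{23}^{\pm1}=\ca_{23}\,\beta_{12}^{\mp1}.$$
Expanding the half twists, we obtain
$$(c-1)\,\ca_{23}=A^{\pm2}(c'-1)\,\ca_{12}$$
for both signs. Since $k\geq2$ we have $A^4\neq1$, so both sides vanish. Caps are surjective, and thus $c=c'=1$.

The Kauffman relations are \eqref{Kauffman} and the formula for $\ca\circ\cu$. The exponents in Lemma \ref{Fusion} are constant, so all the maps are holomorphic in $\sigma$.
\end{proof}

Theorem \ref{thm:Main2} is the case $S=\Sigma$, $\xi=\cO$, for which $\bL(\emptyset)=\cV_k(\sigma)$.

\section{Hecke modifications and the spectrum of a Wilson loop}\label{Hecke}

\begin{thm}\label{Spectrum}
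Let $\gamma$ be a simple closed curve along which the holonomy of $\sigma$ has eigenvalues $\ell^{\pm1}$ with $|\ell|\neq1$. Then every eigenvalue of $\gamma$ on $\cV_k(\sigma)$ is of the form $a+a^{-1}$ with $a^{2k}=\ell^2$.
\end{thm}

Let $S$ be an annular neighbourhood of $\gamma$, written as a horizontal strip modulo $z\mapsto z+1$. Choose $x_0\in S$ and put $\xi=\cO(x_0)$. Trivialize $\xi$ over $S$. Its canonical section becomes a function $s$ whose only zero is a simple one at $x_0$.

We consider a point $x$ of weight $k$ and two further points $y_1,y_2$ of weight $1$. Let $N$ be the bundle with fibres
$$N_{x,y_1,y_2}=H^0\big(\fM_{\xi(-x)},\fL'^k\otimes E'_{y_1}\otimes E'_{y_2}\otimes\cF_\sigma\big).$$
At $x=x_0$ this is $\Phi_{\cO}(1,1)$.

\begin{prop}\label{HeckeMap}
There is a surjection ${\mathsf H}:\Phi_\xi(k,1,1)\to\sigma_x\otimes N$ with the following properties.
\begin{enumerate}
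\item For fixed $y_1,y_2$, it intertwines $\nabla_x$ with the tensor product of the connection of $\sigma$ and a connection on $N$.
\item For $x=x_0$, it intertwines the KZ connection in $y_1,y_2$ with that of $\Phi_\cO(1,1)$, twisted by a rank one connection with the monodromy of $(s(y_1)s(y_2))^{1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\cE=\fL'^{k-2}\otimes E'_{y_1}\otimes E'_{y_2}$, and consider the relative de Rham complex
\begin{equation}\label{deRham}
p^*\cA\otimes p'^*\cE\longrightarrow p^*\cA\otimes p'^*\cE\otimes\Omega_{p'}.
\end{equation}
Fix $x$. By \eqref{HeckeLines} and Proposition \ref{Bundle}, the two terms have no higher cohomology, and their spaces of sections are $\Phi_\xi(k-2,1,1)$ and $\Phi_\xi(k,1,1)$. Pushing forward along $p'$ instead and using Theorem \ref{BDthm}(3), we get an exact sequence
$$0\to\Phi_\xi(k-2,1,1)\to\Phi_\xi(k,1,1)\xrightarrow{\ {\mathsf H}\ }\sigma_x\otimes N\to0.$$

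To prove (1), let $\widehat Z$ be the space of triples $(x,E,b)$, where $b=(b_1,b_2)$ is a formal frame at $x$ of determinant one. Let $E'$ be spanned near $x$ by $(z-x)b_1$ and $b_2$. This makes $\widehat Z$ a torsor over $Z$ under an Iwahori group. We take the basis $e,h,f$ with $hb_1=b_1$ and $fb_1=b_2$. The vector $b_1$ trivializes $Q$, so by \eqref{HeckeLines} the affine algebra at $x$ acts at level $k-2$ on the pullback of $\cE$.

Put $h'_0=[e_1,f_{-1}]=h_0+k-2$ and $h'_n=h_n$ for $n\neq0$. Define
$${\mathfrak i}=\langle e_{n+1},h'_n,f_n : n\geq0\rangle,\qquad{\mathfrak k}={\mathfrak i}\oplus\C f_{-1},\qquad\partial'=\partial_x+\tfrac12h_{-1}.$$
Both ${\mathfrak i}$ and ${\mathfrak k}$ are Lie algebras, and
\begin{equation}\label{Brackets}
[\partial',e_n]=(1-n)e_{n-1},\qquad[\partial',h'_n]=-nh'_{n-1},\qquad[\partial',f_n]=-(n+1)f_{n-1}.
\end{equation}
As vector fields, ${\mathfrak i}$ spans the tangents to the fibres of $\widehat Z\to Z$, and ${\mathfrak k}$ spans those of $\widehat Z\to\fM'$. Sections of $p'^*\cE$ on $Z$ have $h_0$-weight $2-k$, so they are killed by ${\mathfrak i}$. Thus ${\mathfrak k}$ defines a connection on $p'^*\cE$ along the fibres of $p'$. It is the canonical one, since ${\mathbb P}^1$ has no holomorphic one-forms.

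Consider the vector field which moves $x$ while fixing ${\mathbb P}(E')$ and its projective frame $((z-x)b_1,b_2)$. It differs from $\partial_x$ by a multiple of $h_{-1}$ and it normalizes ${\mathfrak k}$, so it is $\partial'$. By \eqref{Brackets}, the operator $\partial'$ descends to a connection on $\cE$ in the $x$-direction. Together with the $D$-module structure of $\cA'$, this gives a connection on $N$. By Theorem \ref{BDthm}(3), the Gauss--Manin connection of \eqref{deRham} is the tensor product connection on $\sigma\otimes N$.

Now let $\phi$ be a section of $\Phi_\xi(k,1,1)$, and let $v\in(S^k\C^2)^*$ take the coefficient of $b_1^k$. Then $hv=-kv$, $fv=0$ and $fev=kv$. Define a one-form $\omega$ on ${\mathfrak k}\oplus\C\partial'$ by
$$\omega({\mathfrak i})=0,\qquad\omega(f_{-1})=\phi(v),\qquad\omega(\partial')=\tfrac1k\phi(ev).$$
It descends to $Z$ if $a\cdot\omega(w)=\omega([a,w])$ for $a\in{\mathfrak i}$ and $w=f_{-1},\partial'$. By \eqref{Brackets}, both sides vanish for all basis elements $a$, except in the two cases
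$$h'_0\,\omega(f_{-1})=-2\phi(v)=\omega([h'_0,f_{-1}]),\qquad f_0\,\omega(\partial')=\phi(v)=\omega([f_0,\partial']).$$
So $\omega$ extends the relative one-form $\phi$ to the $x$-direction. Using $[\partial',f_{-1}]=0$ and \eqref{Sugawara}, we find
$$d\omega(\partial',f_{-1})=\partial_x\phi(v)+\tfrac12h_{-1}\phi(v)-\tfrac1kf_{-1}\phi(ev)=(\nabla_x\phi)(v).$$
That is, $d\omega=dx\wedge\nabla_x\phi$. By the definition of the Gauss--Manin connection, this proves (1).

For (2), fix $x=x_0$. Near $y_i$ we have $E'=E$, and multiplication by $s^{1/2}$ takes frames of $E$ of determinant one to frames of $E'$ of determinant one. With this identification, the affine algebra at $y_i$ and $\partial_{y_i}$ act on the space of frames over $Z$. They are compatible with $p$, with $p'$ and with the isomorphism $p'^*\fL'=p^*\fL\otimes Q$. Hence they act on the complex \eqref{deRham}, and they commute with the isomorphism of Theorem \ref{BDthm}(3), which is a map of $D$-modules. The KZ connection in $y_i$ is built from these operators, so ${\mathsf H}$ preserves it up to the change of frames by $s^{1/2}$.
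\end{proof}

\begin{proof}[Proof of Theorem \ref{Spectrum}]
We use configurations in $S$ whose points lie on distinct horizontal circles and have the constant vertical framing. Let $W$ be the monodromy of one point around its circle. Let $\gamma_-$ and $\gamma_+$ be the Wilson loops along the circles just below and just above it. Seen in the projection of $S\times[0,1]$ to $\gamma\times[0,1]$, each of them crosses the strand of this point once, on opposite sides. Resolving the crossing by Proposition \ref{Functor} gives
\begin{equation}\label{Loops}
\gamma_-=AW+A^{-1}W^{-1},\qquad\gamma_+=A^{-1}W+AW^{-1}
\end{equation}
for one of the two directions of travel. We fix that direction.

Take $\xi=\cO(x_0)$ and points $x_1,\dots,x_k,y_1,y_2$ of weight $1$, in increasing order of height in the strip, with the $x_i$ clustered near $x_0$. Let $W_1,\dots,W_k$ and $Y$ be the monodromies of $x_1,\dots,x_k$ and $y_1$. They commute. Let $\gamma_0$ be the loop below $x_1$ and $\gamma_i$ the loop just above $x_i$, so that $\gamma_k$ is also the loop just below $y_1$.

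Let $(\mu_1,\dots,\mu_k,\mu)$ be a joint eigenvalue of $(W_1,\dots,W_k,Y)$, and put $a=a_k=A\mu$. If $\gamma_i$ has eigenvalue $a_i+a_i^{-1}$, then \eqref{Loops} gives $\mu_i=Aa_i^{\epsilon_i}$ for a sign $\epsilon_i$, and we may take $a_{i-1}=A^{2\epsilon_i}a_i$. With $m=\sum\epsilon_i$ we obtain
\begin{equation}\label{Eigen}
a_0=A^{2m}a,\qquad\mu_1\cdots\mu_k=A^{m^2}a^m,\qquad|m|\leq k.
\end{equation}

Applying Lemma \ref{Fusion} $k-1$ times embeds $\bL_\xi(k,1,1)$ in $\bL_\xi(1,\dots,1)$. The embedding takes the monodromy of $x$ to $W=W_1\cdots W_k$, and it respects the motions of $y_1$ away from the cluster. Let $Y'$ be the monodromy which carries $y_1$ below the cluster, around the annulus, and back along the same path. By \eqref{Loops},
$$\gamma_0=AY'+(AY')^{-1},\qquad\gamma_k=AY+(AY)^{-1}.$$
By Proposition \ref{HeckeMap}, the operators $W$, $Y$ and $Y'$ descend to the quotient $\sigma_{x_0}\otimes\bL_\cO(1,1)$ of this subspace, where
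$$W=\sigma(\gamma)\otimes C,\qquad Y=\pm1\otimes Y_0,\qquad Y'=-Y.$$
Here $C$ is some invertible operator and $Y_0$ is the monodromy of $y_1$ on $\bL_\cO(1,1)$. The last equality holds because the two loops differ by a circuit around $x_0$, which changes the sign of $s^{1/2}$ and acts trivially on $\bL_\cO(1,1)$. In particular $\gamma_0=-\gamma_k$ on the quotient.

Let $\mu$ be any eigenvalue of $Y$ on the quotient, and let $a=A\mu$. Since $C$ commutes with $Y_0$, there is $\eta\neq0$ such that both triples
$$\big(\ell^{\pm1}\eta,\ \mu,\ -a-a^{-1}\big)$$
are joint eigenvalues of $(W,Y,\gamma_0)$ on this subquotient. Each of them comes from a joint eigenvalue of $(W_1,\dots,W_k,Y)$ on the whole space. By \eqref{Eigen}, there are integers $m_\pm$ with $|m_\pm|\leq k$ and
$$\ell^{\pm1}\eta=A^{m_\pm^2}a^{m_\pm},\qquad A^{2m_\pm}a\in\{-a,-a^{-1}\}.$$
As $|\ell|\neq1$, the first condition forces $m_+\neq m_-$ and $|a|\neq1$. The second then gives $A^{2m_\pm}=-1$. Hence $\{m_+,m_-\}=\{k,-k\}$, and $\ell^2=a^{\pm2k}$.

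Finally, the loop $\gamma$ placed below $y_1$ acts on $\bL_\cO(1,1)$ by $AY_0+(AY_0)^{-1}$. We have just shown that all its eigenvalues have the required form. The surjection $\ca:\bL_\cO(1,1)\to\cV_k(\sigma)$ intertwines the two actions of $\gamma$, which completes the proof.
\end{proof}

\section{Proof of the theta group theorem for Higgs bundles}\label{Proof}

Let $\sigma_0\in\Op$ be the Fuchsian projective structure. For $\sigma$ near $\sigma_0$ the holonomy is quasi-Fuchsian, so Theorem \ref{Spectrum} applies to every essential simple closed curve.

\begin{lemma}\label{Rigid}
Let $\sigma$ be sufficiently close to $\sigma_0$. If $\rho\in X$ satisfies $(\tr\rho(\gamma))^2=(\tr\sigma(\gamma))^2$ for all simple closed curves $\gamma$, then $\rho=\hol(\sigma)$.
\end{lemma}

\begin{proof}
Present the surface as a $4g$-gon with opposite sides identified. The sides give generators $c_1,\dots,c_{2g}$ of $\pi_1\Sigma$, any two of which cross exactly once. Hence $c_ic_j$ and $c_ic_j^{-1}$ are essential simple closed curves for $i\neq j$. The half turn of the polygon induces the hyperelliptic involution $\iota:c_i\mapsto c_i^{-1}$.

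Lift $\rho$ to ${\rm SL}(2,\C)$ so that $\tr\rho(c_i)=\tr\sigma(c_i)$ for all $i$. In the identity
$$\tr c_i\,\tr c_j=\tr c_ic_j+\tr c_ic_j^{-1}$$
all three terms are non-zero for $\sigma$. The left side is the same for $\rho$, and the terms on the right agree up to sign. So they agree exactly. The trace-free parts of the $\rho(c_i)$ and of the $\sigma(c_i)$ therefore have the same Gram matrix. By the invariant theory of ${\rm O}(3,\C)=\pm{\rm SO}(3,\C)$, the character of $\rho$ is that of $\sigma$ or that of $\sigma\circ\iota$.

If $g=2$, then $\iota$ acts trivially on quasi-Fuchsian space and we are done. If $g\geq3$, then $\iota$ has infinitely many conjugates in the mapping class group. We may thus choose the polygon so that $\iota$ does not fix $\sigma_0$ in Teichm\"uller space. Some simple closed curve $\gamma$ then has $(\tr\sigma_0(\iota\gamma))^2\neq(\tr\sigma_0(\gamma))^2$. This persists for $\sigma$ near $\sigma_0$, and excludes $\sigma\circ\iota$.
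\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main3}]
Let $\sigma$ be close to $\sigma_0$, and let $\rho\in X$ be the shadow of an irreducible submodule of $\cV_k(\sigma)$. By Theorem \ref{Spectrum}, the only eigenvalue of $T_k(\gamma)^2=T_{2k}(\gamma)+2$ is $(\tr\sigma(\gamma))^2$. So $\rho=\hol(\sigma)$, by Theorem \ref{FKLthm}(1) and Lemma \ref{Rigid}. By Theorem \ref{FKLthm}(2) the submodule has dimension $2^gk^{3g-3}$, and by Theorem \ref{thm:Main1} it is all of $\cV_k(\sigma)$.

Thus each central element $F\in\cO(X)$ acts on $\cV_k(\sigma)$ by the scalar $F(\hol(\sigma))$ for $\sigma$ in a non-empty open subset of $\Op$. Both sides are holomorphic in $\sigma$, so this holds on all of $\Op$. The holonomy of any projective structure is non-elementary \cite{GKM}, and hence is a smooth point of $X$. For every $\sigma$, the action therefore factors through a matrix algebra whose size is $\dim\cV_k(\sigma)$. This algebra is simple, so it maps isomorphically onto $\End\cV_k(\sigma)$.
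\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main4}]
By the theorem of Gallo, Kapovich and Marden \cite{GKM}, every non-elementary point of $X$ is the holonomy of a projective structure on the oriented surface. There is only one irreducible representation with that shadow, which gives (1). Two projective structures with the same holonomy give isomorphic irreducible representations. By Schur's lemma the isomorphism is unique up to a scalar, which gives (2).

For (3), Dumas and Kent proved that a Bers slice, and hence $\hol(\Op)$, is Zariski dense in $X$ \cite{DK}. Over the smooth locus of $X$, the sheaf $\Sk$ is a vector bundle. An element which acts by zero vanishes on a Zariski dense subset of this locus, so it is annihilated by a non-zero central element. Since $\Sk$ is a domain, it is zero.
\end{proof}

\section{Pants decompositions and theta functions with characteristics}\label{Pants}

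\begin{proof}[Proof of Theorem \ref{thm:Main5}]
The relations among the $\gamma_i$ in $H_1(\Sigma,\Z/2)$ are generated by the $2g-2$ pairs of pants, and they form a space of dimension $2g-3$. Hence
$$|\Gamma|=(2k)^{3g-3}/2^{2g-3}=\dim\cV_k(\sigma).$$
Choose one joint eigenvalue $(a_i+a_i^{-1})$ of the commuting operators $\gamma_i$. By Theorem \ref{Spectrum} we may assume that $a_i^{2k}=\ell_i^2$. Since $|a_i|>1$, distinct points of the orbit $\Gamma\cdot(a_i)$ give distinct tuples $(a_i+a_i^{-1})$.

We compare the trace of $\prod_iT_{l_i}(\gamma_i)$ with the sum of $\prod_i(a_i^{l_i}+a_i^{-l_i})$ over this orbit. For any choice of signs, the character $\prod_i\zeta_i^{\pm l_i}$ of $\Gamma$ is trivial exactly when $k$ divides every $l_i$ and $\sum_i(l_i/k)\gamma_i=0$ modulo $2$. In that case the summand is constant on the orbit and the operator is a scalar, by Theorem \ref{FKLthm}(3), so the trace and the sum agree. In the other case the sum vanishes. So does the trace, because by Theorem \ref{thm:Main3} it is a multiple of the value of the reduced trace at $\hol(\sigma)$.

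These products span the polynomials in the $\gamma_i$. The joint spectrum is therefore the orbit, and each of its points has multiplicity one.
\end{proof}

\end{document}
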